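\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\bM{\mathbb{M}}
\def\cS{\mathcal{S}}
\def\cG{\mathcal{G}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\Adm{\mathrm{Adm}}
\def\Sh{\mathrm{Sh}}
\def\Sym{\mathrm{Sym}\,}
\def\Tr{\mathrm{Tr}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Frac{\mathrm{Frac}\,}
\def\PP{P\!P}
\def\tW{\widetilde{W}}
\def\oS{\overline{S}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Tautological rings of Shimura varieties\\ at primes of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the tautological ring of the special fiber of a compact Shimura variety of Hodge type with parahoric level structure. It is obtained from piecewise polynomial functions on the admissible alcoves by imposing relations that come from Frobenius, and it is dual to the span of the EKOR strata. We prove a proportionality theorem that gives the degree of every tautological class on every Kottwitz--Rapoport stratum. We also compute the products of tautological classes with these strata in the Chow groups of Shimura varieties that need not be compact.
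\end{abstract}

If a compact Shimura variety of Hodge type has good reduction at an odd prime $p$, then the tautological intersection theory of its special fiber is completely understood. The Chern classes of automorphic bundles generate a copy of the cohomology ring of the compact dual, the closed Ekedahl--Oort strata form a basis of this ring, and Hirzebruch's proportionality principle gives all intersection numbers \cite{WZ}. When the level at $p$ is only parahoric, the special fiber is in general singular and reducible. The compact dual degenerates to a union of affine Schubert varieties, and the Ekedahl--Oort strata give way to the Kottwitz--Rapoport (KR) and EKOR strata \cite{HR}. The dimensions and closure relations of these strata are known \cite{SYZ}. To our knowledge, neither the tautological ring nor its intersection numbers with the strata have been determined. The obvious guess, that each closed KR stratum is proportional to the corresponding Schubert variety, is false.

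We solve both problems for the integral models of Kisin and Pappas, under the hypotheses recalled in Section~\ref{prelim}. Let $I \subset K$ be an Iwahori and a parahoric subgroup at $p$. Let $S_K$ be the geometric special fiber of the integral model $\cS_K$ of level $K$. Let $M_K$ be that of the local model, with its action of the parahoric group scheme $\cG_K$. The local model diagram is a smooth morphism
\[
\lambda_K : S_K \rightarrow [\cG_K \backslash M_K].
\]
Since these spaces are singular, we work with rational Chow cohomology. The \emph{tautological ring} of $S_K$ is the image of $\lambda_K^* : A^*_{\cG_K}(M_K) \rightarrow A^*(S_K)$. At hyperspecial level this is the definition of \cite{WZ}.

Let $T$ be the reductive quotient of the special fiber of $\cG_I$, a torus over $\F_p$. Put $\Lambda = \Sym X^*(T)_\Q$, and let $F$ be the automorphism of $\Lambda$ given by pulling back characters along the Frobenius endomorphism of $T$. The Iwahori--Weyl group $\tW$ acts on the rational points $\fa$ of the extended apartment, an affine space under $X_*(T)_\Q$. We write $\bar w$ for the linear part of $w \in \tW$, and $W_0$ for the finite reflection group of all linear parts. The admissible set $\Adm \subset \tW$ has a unique element $\tau$ of length zero. By a \emph{lower set} we mean a finite set $\Omega \ni \tau$, in the coset of the affine Weyl group containing $\tau$, that is closed under going down in the Bruhat order.

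A \emph{piecewise polynomial} on $\Omega$ assigns a polynomial to each of the corresponding alcoves, so that mirror images agree on the mirror:
\[
\PP(\Omega) = \{ (f_w) \in \cO(\fa)^\Omega : f_w = f_{sw} \mbox{ on } \fa^s, \mbox{ for all reflections } s \mbox{ with } w, sw \in \Omega\}.
\]
This ring is filtered by degree. Let $B(\Omega) \subset \Lambda^\Omega$ be the associated graded ring of leading terms. Each $h \in \Lambda$ gives two elements of $B(\Omega)$, the constant tuple $h$ and the tuple $r(h) = (\bar w h)_w$.

Let $W_K \subset \tW$ be the finite Weyl group of $K$. Put $\Lambda_K = \Lambda^{W_K}$ and $\Omega_K = W_K \Adm\, W_K$, and define
\begin{align*}
B_K &= \{ f \in B(\Omega_K) : f_{uwu'} = \bar u f_w \mbox{ for } u, u' \in W_K \}, \\
R_K &= B_K \,/\, \big( h - r(Fh) : h \in \Lambda_K \big).
\end{align*}

\begin{theorem} \label{main}
The ring $A^*_{\cG_K}(M_K)$ is naturally isomorphic to $B_K$, and $\lambda_K^*$ factors through $R_K$. If $\cS_K$ is proper, then $R_K$ maps isomorphically onto the tautological ring of $S_K$. In this case the degrees on the closed EKOR strata of dimension $i$ form a basis of the dual of $R_K^i$.
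\end{theorem}

\noindent In particular, the classes of the closed EKOR strata are linearly independent, and the Betti numbers of the tautological ring count these strata.

Intersection numbers at level $K$ can be computed after pulling back to Iwahori level. For $w \in \Adm$, let $X_w \subset M_I$ be the Schubert variety and let $\oS_w \subset S_I$ be the closed KR stratum; both have dimension $\ell(w)$. Let $C = \Lambda / \Lambda^{W_0}_+ \Lambda$ be the coinvariant algebra. For $f \in B(\Adm)$ of degree $\ell(w)$, put
\[
t_w(f) = \Tr \Big( h \mapsto \int_{X_w} f \cdot r(Fh) \ \Big| \ C \Big).
\]
The integral is equivariant, with values in $\Lambda$, and is given by $\ell(w)$ divided differences. Thus $t_w(f)$ is computed by finite linear algebra from the root datum and Frobenius. When the Shimura variety $\Sh_I$ is compact, with compact dual $\check D$, let ${\bf c} = \chi(\Sh_I)/\chi(\check D)$ be its Hirzebruch proportionality constant.

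\begin{theorem} \label{proportionality}
Suppose $\cS_I$ is proper. For all $w \in \Adm$ and all $f \in B(\Adm)$ of degree $\ell(w)$,
\[
\int_{\oS_w} \lambda_I^* f \ = \ {\bf c} \cdot \frac{t_w(f)}{\Tr(F \,|\, C)}.
\]
\end{theorem}

\noindent If one formally sets $p = 0$, the right hand side becomes ${\bf c} \int_{X_w} f$. So the naive guess is the constant term of the correct formula.

The study of tautological rings in characteristic $p$ began with van der Geer's work on the moduli of abelian varieties \cite{vdG}. Ekedahl and van der Geer computed the classes of the Ekedahl--Oort strata there, and observed that they deform Schubert classes with $p$ as parameter \cite{EvdG}. Wedhorn and Ziegler treated all Shimura varieties of Hodge type at good primes \cite{WZ}, using Brokemper's presentation of the Chow ring of the stack of $G$-zips \cite{Brokemper}. Our relations extend those of Brokemper, and for hyperspecial $K$ Theorem~\ref{main} recovers the compact case of the structure theorem of \cite{WZ}. Over function fields, traces of Frobenius appear as tautological intersection numbers in the work of Feng, Yun, and Zhang \cite{FYZ}.

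What is new here is the passage to bad reduction, where there is no smooth ambient space and no Poincar\'e duality. We describe Chow cohomology classes on the local model by their restrictions to orbits, as Payne did for singular toric varieties \cite{Payne}. For this we use the duality theorem of Fulton, MacPherson, Sottile, and Sturmfels \cite{FMSS} and the nil-Hecke ring of Kostant and Kumar \cite{KK}. The Frobenius relations then leave room for only one degree functional, up to a scalar, and the traces $t_w$ exhibit it.

In the last two sections we compute products of tautological classes with KR strata without assuming compactness, and compare $R_K$ with the cohomology of the local model. We do not treat toroidal compactifications. For noncompact Shimura varieties we do not claim that our relations are the only ones.

\section{Preliminaries} \label{prelim}

All Chow groups have rational coefficients. We write $A^*$ for operational Chow cohomology \cite[Chapter 17]{IT}, and use the equivariant theory of \cite{EG1}. Pullback along a proper surjective morphism is injective on $A^*$, since every cycle lifts after any base change; compare \cite{Kimura}.

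Let $(G,D)$ be a Shimura datum of Hodge type, and fix a sufficiently small level away from $p$. Assume that $p > 2$, that $G$ splits over a tame extension of $\Q_p$, and that $p \nmid |\pi_1(G^{\rm der})|$. Assume also that $I$ and $K$ are connected stabilizers to which the construction of \cite{KP}, as corrected in \cite{KPZ}, applies. We work over the ring of integers of a finite extension of $\breve\Q_p$, with residue field $k = \overline{\F}_p$. We use the following facts, for $K$ and for $I$.

\begin{enumerate}
\item[(S1)] The local model $\bM_K$ is a flat projective model of $\check D$, with an action of $\cG_K$ and an equivariant ample line bundle. The integral model $\cS_K$ has a smooth morphism to $[\cG_K \backslash \bM_K]$, extending the one that defines automorphic bundles \cite{KP, KPZ}. The special fiber $M_K$ is the reduced union of the Schubert varieties indexed by $\Omega_K/W_K$ in an affine flag variety over $k$, and these are normal. The points of $\check D$ fixed by a maximal $\breve\Q_p$-split torus, which are finite in number, specialize in $\bM_I$ to the points of $M_I$ given by translations in $\tW$ \cite{PZ}.

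\item[(S2)] The perfection of $M_K$ is the admissible locus in the Witt vector flag variety, compatibly with the group actions, the labels of the cells, and the change of parahoric \cite{HPR, AGLR}. The perfection of $S_K$ carries a shtuka, that is, a $\cG_K$-torsor $\cE$ over the Witt vectors with a modification $\sigma^* \cE \dashrightarrow \cE$. There the torsor of the local model diagram is the reduction of $\sigma^*\cE$ modulo $p$, and $\lambda_K$ records the position of $\cE$ relative to $\sigma^* \cE$. See \cite[Section 4.9]{PR} and \cite[Appendix A]{DHKZ}.

\item[(S3)] There is a proper surjective morphism $\pi : \cS_I \rightarrow \cS_K$, extending the natural map on generic fibers and compatible with the shtukas \cite{Zhou, PR}.
\end{enumerate}

\noindent For a chain of abelian varieties, $\sigma^*\cE$ is the chain of contravariant Dieudonn\'e modules. Then $\cE$ is the chain of images of Verschiebung, which lifts the Hodge filtrations.

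The KR stratum $S_w \subset S_I$ is the preimage of the Schubert cell of $w$. Since $\lambda_I$ is smooth, its closure $\oS_w$ is the preimage of $X_w$ and is normal, and $S_\tau$ is a finite set of reduced points. Let $E_K$ be the set of $w \in \Omega_K$ that are minimal in $wW_K$. By a theorem of He, $E_K \subset \Adm$ \cite[Theorem 6.1]{He2}. For $w \in E_K$ the map $\pi$ is quasi-finite on $S_w$, and the varieties
\[
Z_w = \pi(\oS_w), \qquad w \in E_K,
\]
are the closed EKOR strata \cite[Section 6]{HR}, \cite{SYZ, GLX}. Our label $w$ is the inverse of the one in \cite{HR}, which records the position of $\sigma^*\cE$ relative to $\cE$.

For a simple affine reflection $s$, let $\alpha_s$ be the weight of $T$ on the tangent line to $X_s \cong \mathbb{P}^1$ at the base point. Let $a_s$ be the affine function with gradient $\alpha_s$ that vanishes on $\fa^s$. In the skew group algebra $\Frac \cO(\fa) \rtimes \tW$, put
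\[
\delta_s = a_s^{-1}(1-s), \qquad \delta_w = \delta_{s_1} \cdots \delta_{s_l} \omega,
\]
where $w = s_1 \cdots s_l \omega$ is reduced and $\ell(\omega) = 0$. We recall from \cite{KK} that $\delta_w$ is independent of the reduced word, and that the $\delta_w$ are an $\cO(\fa)$-basis of a subring $N$ containing $\tW$. The product $\delta_s \delta_w$ is $\delta_{sw}$ if $sw > w$ and is zero otherwise, and similarly on the right. Only elements $v \leq w$ occur in $\delta_w$. Up to sign, the coefficient of $w$ is the reciprocal of the product of the equations of the $\ell(w)$ walls $\fa^s$ with $sw < w$.

Replacing each affine root by its gradient gives elements $\partial_w$ of $\Frac \Lambda \rtimes \tW$ that satisfy the same relations. For $n = \sum n_v v$ in this algebra and a tuple $f = (f_v)$, we write $\<n, f\> = \sum n_v f_v$. We also write $\partial_s$ for the operator $h \mapsto (h - \bar s h)/\alpha_s$ on $\Lambda$.

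Frobenius acts on $\tW$ by an automorphism $\sigma$ that permutes the simple reflections and preserves $W_K$. We have $F \alpha_{\sigma(s)} = p \alpha_s$ and $F \circ \overline{\sigma(s)} = \bar s \circ F$. Therefore
\begin{equation} \label{commute}
\partial_s F = p \, F \partial_{\sigma(s)}.
\end{equation}
Each $\bar w F$ acts on $X^*(T)_\Q$ as $p$ times an automorphism of finite order. It follows that $1 - \bar w F$ is invertible on $X^*(T)_\Q$. It also follows that
\[
\gamma(w) := \Tr(\bar w F \,|\, C)
\]
is an integer congruent to $1$ modulo $p$, and so is nonzero.

\section{Chow cohomology of local models}

Define tuples $\xi^w$ by the expansions $v = \sum_w \xi^w_v \partial_w$. Then $\xi^w_v = 0$ unless $w \leq v$, and $\<\partial_v, \xi^w\>$ is $1$ if $v = w$ and $0$ otherwise.

\begin{lemma} \label{basis}
For any lower set $\Omega$, the $\xi^w$ with $w \in \Omega$ form a $\Lambda$-basis of $B(\Omega)$. Hence a tuple $f \in (\Frac \Lambda)^\Omega$ lies in $B(\Omega)$ if and only if $\<\partial_w, f\> \in \Lambda$ for all $w \in \Omega$.
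\end{lemma}

\noindent \emph{Proof:} Write $v = \sum_w \tilde\xi^w_v \delta_w$ in $N$. Then $\tilde\xi^w$ is a tuple of polynomials of degree at most $\ell(w)$, with leading term $\xi^w$. Let $s$ be any reflection and $a$ an equation of its wall. Since $s$ is conjugate to a simple reflection, $1 - s \in aN$. Thus $v - sv \in aN$, which shows that $\tilde\xi^w \in \PP(\Omega)$.

Now let $f \in \PP(\Omega)$ have degree at most $i$, and let $w$ be minimal with $f_w \neq 0$. Then $f_w$ vanishes on the $\ell(w)$ distinct walls $\fa^s$ with $sw < w$. So $f_w = g \tilde\xi^w_w$, with $\deg g \leq i - \ell(w)$. Subtracting $g \tilde\xi^w$ and repeating, we get $f = \sum g_w \tilde\xi^w$ with $\deg g_w \leq i - \ell(w)$. Hence the $\xi^w$ span $B(\Omega)$. They are independent by triangularity. \hfill $\Box$

\vspace{10 pt}

Let $X_\Omega$ be the union of the Schubert varieties $X_w$ for $w \in \Omega$. The Iwahori group acts on it through a connected solvable group $H$ with maximal torus $T$. We denote $H$-equivariant groups by the index $I$.

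\begin{lemma} \label{Iwahori}
The classes $[X_w]$, for $w \in \Omega$, form a $\Lambda$-basis of $A_*^I(X_\Omega)$. Restriction to the $T$-fixed points maps $A^*_I(X_\Omega)$ isomorphically onto $B(\Omega)$, and $\int_{X_w} f = \<\partial_w, f\>$.
\end{lemma}

\noindent \emph{Proof:} We use the argument of \cite{FMSS}; see also \cite{Totaro, Gonzales}. For every $H$-scheme $Y$, the map
\[
\bigoplus_{w \in \Omega} A_*^I(Y) \rightarrow A_*^I(X_\Omega \times Y), \qquad (\beta_w) \mapsto \sum [X_w] \times \beta_w,
\]
is bijective. Indeed, replacing $H$ by $T$ does not change these groups, and the Schubert cells are linear representations of $T$. The localization sequences for the cells split, because every Chow or higher Chow class on the product of a cell with $Y$ is pulled back from $Y$. Taking $Y$ to be a point gives the first assertion.

Given an equivariant map $Y \rightarrow X_\Omega$ and a class $\beta \in A_*^I(Y)$, push $\beta$ forward along the graph and write the result as $\sum [X_w] \times \beta_w$. The projection formula shows that
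\[
f \cap \beta = \sum_w \Big( \int_{X_w} f \Big) \beta_w
\]
for all $f \in A^*_I(X_\Omega)$. Conversely, $\beta \mapsto \beta_w$ commutes with proper pushforward, flat pullback, and Gysin maps, so it is an operational class. Its integral over $X_v$ is $1$ for $v = w$ and $0$ otherwise, as one sees by projecting the diagonal of $X_v$ to the first factor. Therefore $A^*_I(X_\Omega) = \Hom_\Lambda(A_*^I(X_\Omega), \Lambda)$.

The localization formula \cite{EG2} on a Bott--Samelson resolution of $X_w$ reads $\int_{X_w} f = \<\partial_w, f\>$. The lemma now follows from Lemma \ref{basis}. \hfill $\Box$

\vspace{10 pt}

The group $W_K$ has commuting left and right actions on tuples indexed by $\Omega_K$, given by $(uf)_v = \bar u f_{u^{-1}v}$ and $(fu)_v = f_{vu^{-1}}$. The left action is semilinear over the constants $\Lambda$ and fixes $r(\Lambda)$. The right action is semilinear over $r(\Lambda)$ and fixes the constants.

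\begin{lemma} \label{Morita}
Both actions preserve $B(\Omega_K)$. The subring $B'$ of right invariants is $\Lambda \otimes_{\Lambda_K} B_K$, and $h \otimes f \otimes g \mapsto h f\, r(g)$ is an isomorphism
\[
\Lambda \otimes_{\Lambda_K} B_K \otimes_{\Lambda_K} \Lambda \ \cong \ B(\Omega_K).
\]
\end{lemma}

\noindent \emph{Proof:} Let $s \in W_K$ be simple. The module $\bigoplus_{w \in \Omega_K} \Lambda \partial_w$ is stable under multiplication on either side by $\Lambda$ and by $\partial_s$. For $n$ in this module and $f \in B(\Omega_K)$, we have
\begin{align*}
\<n, f - sf\> &= (1 - \bar s)\<n, f\> + \bar s \big( \alpha_s \< \partial_s n, f\> \big), \\
\<n, f - fs\> &= \< n \alpha_s \partial_s, f \>.
\end{align*}
By Lemma \ref{basis}, the first identity shows that $f - sf \in \alpha_s B(\Omega_K)$. The second shows that $f - fs = r(\alpha_s) f'$, where $f' \in B(\Omega_K)$ is defined by $\<n, f'\> = \<n \partial_s, f\>$.

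So each action extends to the algebra generated by $\Lambda$ and the $\partial_s$ with $s \in W_K$. This algebra is $\End_{\Lambda_K}(\Lambda)$, a matrix algebra over $\Lambda_K$. Hence every module $P$ over it satisfies $P = \Lambda \otimes_{\Lambda_K} P^{W_K}$. Apply this to the right action on $B(\Omega_K)$, and then to the left action on $B'$. \hfill $\Box$

\begin{lemma} \label{parahoric}
Restriction to the $T$-fixed points maps $A^*_{\cG_K}(M_K)$ isomorphically onto $B_K$.
\end{lemma}

\noindent \emph{Proof:} Let $H$ be the image of the Iwahori group in the special fiber of $\cG_K$. Its orbits on $M_K$ are the cells indexed by $E_K$. As in Lemma \ref{Iwahori}, $A^*_H(M_K)$ has a basis dual to the closures of these cells. The projection $X_{\Omega_K} \rightarrow M_K$ is birational on $X_w$ for $w \in E_K$, and lowers the dimension of every other $X_w$. So the dual basis pulls back to $\{\xi^w : w \in E_K\}$, and these elements lie in $B'$. They span $B'$, because $\<n \partial_s, f\> = 0$ for $f \in B'$ and simple $s \in W_K$. Thus $A^*_H(M_K) = B'$.

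The map $q : [H \backslash M_K] \rightarrow [\cG_K \backslash M_K]$ is a flag bundle. So $q^*$ is injective, and its image consists of left invariants. Let $e$ be the top Chern class of the relative tangent bundle. Localization on the fibers gives $q^* q_*(ef) = \sum_{u \in W_K} uf$. Hence every invariant is in the image of $q^*$. \hfill $\Box$

\section{Proof of Theorems \ref{main} and \ref{proportionality}}

For a character $\chi$ of $T$, put $\theta_\chi = \chi - r(F\chi)$, and extend this linearly to $X^*(T)_\Q$. Let $J \subset B(\Omega)$ be the ideal generated by the $\theta_\chi$, and let $R(\Omega) = B(\Omega)/J$. Then $J$ contains $h - r(Fh)$ for every $h \in \Lambda$. In particular $R(\Adm) = R_I$.

\begin{lemma} \label{Frobenius}
The classes $\lambda_I^* \theta_\chi$ vanish in $A^1(S_I)$.
\end{lemma}

\noindent \emph{Proof:} The Witt vector flag variety carries a tautological $T$-torsor. The line bundle associated to a character $\psi$ has weight $\bar w \psi$ at the fixed point $w$. The Iwahori group acts on the admissible locus through its special fiber. The kernel is connected and pro-unipotent, so it acts trivially on the line bundle as well. Hence a $p^m$-th power of this bundle descends from the perfection to an equivariant line bundle on $M_I$. By Lemma \ref{Iwahori}, its first Chern class is $p^m r(\psi)$.

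Let $\cE_T$ be the $T$-torsor obtained from the shtuka $\cE$, and let $\cE_T(\psi)$ be the line bundle associated to $\psi$. By (S2), the tautological torsor pulls back to $\cE_T$, while the torsor of the local model diagram induces $\sigma^* \cE_T$. The latter is the pushout of $\cE_T$ along the Frobenius of $T$. So $(\sigma^*\cE_T)(\chi) \cong \cE_T(F\chi)$ on the perfection of $S_I$. A suitable $p$-power of this isomorphism is defined on $S_I$, which gives $\lambda_I^* \chi = \lambda_I^* r(F\chi)$. \hfill $\Box$

\vspace{10 pt}

For $\beta \in A_*^I(X_\Omega)$, define an operator on $\Lambda$ by $D_\beta(h) = \int r(h) \cap \beta$. If $h$ is invariant under $W_0$, then $r(h) = h$. So $D_\beta$ is $\Lambda^{W_0}$-linear and acts on $C$. For $\beta$ of dimension zero, put
\[
t(\beta) = \Tr(D_\beta F \,|\, C).
\]
Then $t_w(f) = t(f \cap [X_w])$, and we use this notation for every lower set.

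\begin{lemma} \label{trace}
Let $\Omega$ be a lower set, and write $A_* = A_*^I(X_\Omega)$.
\begin{enumerate}
\item The functional $t$ vanishes on the part of $JA_*$ of dimension zero.
\item If $\ell(v) = \ell(w)$, then $t_w(\xi^v)$ is $\gamma(w)$ for $v = w$, and is zero otherwise.
\item The $[X_w]$ form a $\Q$-basis of $A_*/JA_*$, and the $\xi^w$ form a $\Q$-basis of $R(\Omega)$.
\end{enumerate}
\end{lemma}

\noindent \emph{Proof:} If $\beta$ has dimension one, then
\[
D_{\theta_\chi \cap \beta} F = \chi \circ (D_\beta F) - (D_\beta F) \circ \chi.
\]
This is a commutator of operators on $C$, which proves (1).

For (2), only fixed points $u$ with $v \leq u \leq w$ contribute to $\<\partial_w, \xi^v r(h)\>$. There are none unless $v = w$, and in that case the value is $\bar w h$.

For (3), the value of $\theta_\chi$ at $w$ is $(1 - \bar w F)\chi$. Restricting to the open cell of $X_w$ gives
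\[
\theta_\chi \cap [X_w] \ \equiv \ \big( (1 - \bar w F)\chi \big) [X_w] \quad \mbox{modulo } \sum_{v < w} \Lambda [X_v].
\]
Since $1 - \bar w F$ is invertible, every linear form occurs as such a coefficient. By induction on $\ell(w)$, the $[X_w]$ span $A_*/JA_*$ over $\Q$. Similarly, $\theta_\chi \xi^w - ((1 - \bar w F)\chi)\xi^w$ vanishes at all $v$ with $\ell(v) \leq \ell(w)$. It is therefore a $\Lambda$-combination of the $\xi^v$ with $\ell(v) > \ell(w)$. By descending induction, the $\xi^w$ span $R(\Omega)$. Both families are linearly independent by (1) and (2), since $\gamma(w) \neq 0$. \hfill $\Box$

\vspace{10 pt}

Smooth pullback along $\lambda_I$ maps $A_*^I(X_\Omega)$ to the Chow groups of $\lambda_I^{-1}(X_\Omega)$, for $\Omega \subset \Adm$. It preserves dimensions, commutes with cap products, and takes $[X_w]$ to $[\oS_w]$. By Lemma \ref{Frobenius}, it kills $JA_*$.

\begin{lemma} \label{degree}
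Let $\Omega \subset \Adm$ be a lower set. Let $Y$ be an open and closed subscheme of $\lambda_I^{-1}(X_\Omega)$ that is proper over $k$. For $\beta \in A_0^I(X_\Omega)$,
\[
\deg \big( \lambda_I^* \beta |_Y \big) = \#(Y \cap S_\tau) \cdot \frac{t(\beta)}{\gamma(\tau)}.
\]
\end{lemma}

\noindent \emph{Proof:} Both sides vanish on $JA_*$. By Lemma \ref{trace}, the quotient is spanned in dimension zero by the point $[X_\tau]$. Since $t([X_\tau]) = \gamma(\tau)$, the two sides agree on this class. \hfill $\Box$

\vspace{10 pt}

\noindent \emph{Proof of Theorem \ref{proportionality}:} By Lemma \ref{degree}, it is enough to show that
\begin{equation} \label{mass}
\# S_\tau = {\bf c} \, \gamma(\tau)/\gamma(1).
\end{equation}
The maximal $\breve\Q_p$-split torus in (S1) extends to a split torus in $\cG_I$ with special fiber $T$. Specialization of cycles \cite[Section 20.3]{IT} gives a $\Lambda$-linear map from the equivariant Chow groups of $\check D$ to those of $M_I$. It takes $[\check D]$ to $[M_I]$, because $\bM_I$ is flat with reduced special fiber. By localization, $[\check D]$ is a combination of fixed points with coefficients in $\Frac \Lambda$. So (S1) shows that $[M_I]$ is a combination of the fixed points given by translations. At these points $r(h)$ and $h$ have the same value. Therefore
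\[
r(h) \cap [M_I] = h \cap [M_I] \qquad \mbox{for all } h \in \Lambda.
\]

Let $L$ be an equivariant ample line bundle on $\bM_I$. Let $d = \dim \check D$, and let $m > 0$ be the degree of $c_1(L)^d$ on $\check D$, and hence on $M_I$. Put $\beta = c_1(L)^d \cap [M_I]$. We have just seen that $D_\beta$ is multiplication by $m$, so $t(\beta) = m \gamma(1)$. By Lemma \ref{degree}, the line bundle on $\cS_I$ induced by $L$ has degree $\# S_\tau \cdot m \gamma(1)/\gamma(\tau)$ on the special fiber. On the generic fiber it has degree ${\bf c}\, m$, by Hirzebruch's theorem \cite{Hirzebruch}. The two degrees are equal because $\cS_I$ is flat and proper. This proves (\ref{mass}). \hfill $\Box$

\vspace{10 pt}

The constant ${\bf c}$ is nonzero, because the canonical bundle of $\Sh_I$ is ample. So (\ref{mass}) also shows that $S_\tau$ is nonempty.

To pass to level $K$, we need to know that the strata indexed by $E_K$ suffice to detect $R_K$. The argument is a numerical form of the cyclic shift of Deligne and Lusztig \cite{DL} and of He's partial conjugation method \cite{He1}.

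\begin{lemma} \label{shift}
The functionals $t_w$, for $w \in E_K$ of length $i$, form a basis of the dual of $R_K^i$.
\end{lemma}

\noindent \emph{Proof:} Make $B(\Omega_K)$ an algebra over $\Lambda \otimes \Lambda$ by $h \otimes g \mapsto h\, r(Fg)$. Then $R(\Omega_K)$ is its base change along the multiplication map $\Lambda \otimes \Lambda \rightarrow \Lambda$. Since $F$ is an automorphism preserving $\Lambda_K$, Lemma \ref{Morita} gives
\[
R(\Omega_K) = B_K \otimes_{\Lambda_K \otimes \Lambda_K} \Lambda = R_K \otimes_{\Lambda_K} \Lambda.
\]
Now $\Lambda$ is free over $\Lambda_K$, with a basis whose degrees are the lengths of the elements of $W_K$. Hence $R_K$ injects into $R(\Omega_K)$. By Lemma \ref{trace}, the Hilbert series of $R_K$ is
\[
\sum_{w \in \Omega_K} z^{\ell(w)} \Big/ \sum_{u \in W_K} z^{\ell(u)} \ = \ \sum_{w \in E_K} z^{\ell(w)},
\]
and the $t_w$ with $w \in \Omega_K$ of length $i$ span the dual of $R_K^i$. It remains to show that each of them is, on $R_K^i$, zero or a multiple of $t_x$ for some $x \in E_K$.

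Let $f \in B_K^i$, and write $D_v$ for the operator $h \mapsto \<\partial_v, f\, r(h)\>$. Suppose $w \notin E_K$, and write $w = vs$ with $v < w$ and $s \in W_K$ simple. Right invariance of $f$ gives $D_w = D_v \partial_s$. For simple $s' \in W_K$, left invariance of $f\, r(h)$ gives
\[
\partial_{s'} D_v(h) = \< \partial_{s'} \partial_v, f\, r(h) \>.
\]
So $\partial_{s'} D_v$ is $D_{s'v}$ if $s'v > v$, and is zero otherwise. By (\ref{commute}) and the cyclic invariance of the trace,
\[
t_w(f) = \Tr(D_v \partial_s F) = p \, \Tr(D_v F \partial_{\sigma(s)}) = p \, \Tr(\partial_{\sigma(s)} D_v F).
\]
Thus, as functionals on $R_K^i$, either $t_w = 0$ or $t_w = p \, t_{w'}$, where $w' = \sigma(s) v \in \Omega_K$ again has length $i$.

Repeat this step as long as possible. If it never reaches zero or an element of $E_K$, then it returns to an element $y$ already visited. In that case $t_y = p^n t_y$ for some $n > 0$, so $t_y = 0$ and hence $t_w = 0$. \hfill $\Box$

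\vspace{10 pt}

\noindent \emph{Proof of Theorem \ref{main}:} The first assertion is Lemma \ref{parahoric}. By (S2) and (S3), the two natural maps from $S_I$ to $[\cG_K \backslash M_K]$ agree on the perfection. They therefore agree after pulling back along a power of Frobenius, which is injective on $A^*$. So
\[
\pi^* \lambda_K^* f = \lambda_I^* (f|_{\Adm}) \qquad \mbox{for } f \in B_K.
\]
Since $\pi^*$ is injective, Lemma \ref{Frobenius} shows that $\lambda_K^*$ factors through $R_K$.

Now suppose that $\cS_K$, and hence $\cS_I$, is proper. Let $w \in E_K$, and let $Y$ be an irreducible component of $\oS_w$. Since $\oS_w$ is normal, $Y$ is open and closed in it. Let $d_Y$ be the degree of $Y$ over its image, which is a component of $Z_w$. For $f \in B_K$ of degree $\ell(w)$, Lemma \ref{degree} and the projection formula give
\[
\int_{\pi(Y)} \lambda_K^* f = \frac{\#(Y \cap S_\tau)}{d_Y} \cdot \frac{t_w(f)}{\gamma(\tau)}.
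\]
The first factor on the right is nonnegative. It is positive for some $Y$, because $S_\tau$ is nonempty and contained in $\oS_w$. Summing over the components of $Z_w$, we see that the degree on $Z_w$ is a nonzero multiple of $t_w$. By Lemma \ref{shift}, these degrees form a basis of the dual of $R_K$. In particular, $R_K$ injects into $A^*(S_K)$. \hfill $\Box$

\section{Products with Kottwitz--Rapoport strata}

Properness was used only to take degrees. The underlying identities hold in the Chow groups of any of our Shimura varieties, including the Siegel modular varieties with Iwahori level.

\begin{theorem} \label{products}
Let $w \in \Adm$, and let $f \in B(\Adm)$ have degree $i$. Then, in $A_*(\oS_w)$,
\[
\lambda_I^* f \cap [\oS_w] \ = \sum_{v \leq w, \ \ell(v) = \ell(w) - i} \frac{t_w(f \xi^v)}{\gamma(v)} \, [\oS_v].
\]
In particular, if $\oS_w$ is proper and $i = \ell(w)$, then the degree of $\lambda_I^* f$ on $\oS_w$ is $\# S_\tau \cdot t_w(f)/\gamma(\tau)$.
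\end{theorem}

\noindent \emph{Proof:} Apply Lemma \ref{trace} to the lower set $\{v : v \leq w\}$. It gives $f \cap [X_w] \equiv \sum c_v [X_v]$ modulo $JA_*$, with $c_v \in \Q$ and $\ell(v) = \ell(w) - i$. Capping with $\xi^v$ and applying $t$ gives $t_w(f\xi^v) = c_v \gamma(v)$. Now pull back along $\lambda_I$. \hfill $\Box$

\vspace{10 pt}

\noindent For Siegel modular varieties, the last assertion applies to every KR stratum of $p$-rank zero, since the $p$-rank zero locus is proper.

\begin{remark} \emph{The proof of Theorem \ref{products} uses only the smoothness of $\lambda_I$ and Lemma \ref{Frobenius}. It would apply to a toroidal compactification over which both of these extend. Extensions of the shtuka to the boundary are constructed in \cite{MW}, but we have not checked the two properties there.}
\end{remark}

\section{Comparison with the local model}

The duality in Lemma \ref{Iwahori} also holds nonequivariantly. Together with Lemma~\ref{Morita}, it gives
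\[
A^*(M_K) = B'/\Lambda_+ B' = B_K / (\Lambda_K)_+ B_K.
\]
This is the result of formally setting $p = 0$ in the definition of $R_K$. By Lemma~\ref{shift} the two rings have the same Hilbert series, so $R_K$ may be viewed as a deformation of the cohomology ring of $M_K$.

\vspace{10 pt}

\noindent \textbf{Corollary} \emph{Suppose $\cS_K$ is proper.}
\begin{enumerate}
\item \emph{If $W_K$ maps onto $W_0$, then the tautological ring of $S_K$ is isomorphic to $A^*(M_K)$.}
\item \emph{The number of points in the minimal KR stratum of $S_I$ is}
\[
\# S_\tau = \frac{\chi(\Sh_I)}{\chi(\check D)} \cdot \frac{\det(1 - F)}{\det(1 - \bar\tau F)},
\]
\emph{where the determinants are taken on $X^*(T)_\Q$.}
\end{enumerate}

\noindent \emph{Proof:} In the situation of (1), we have $r(h) = h$ for $h \in \Lambda_K$, and $1 - F$ is invertible on each positive degree of $\Lambda_K$. So the ideal defining $R_K$ is generated by $(\Lambda_K)_+$. For (2), take graded traces on $\Lambda \cong \Lambda^{W_0} \otimes C$. This shows that $\gamma(w) \det(1 - \bar w F)$ is independent of $w$. Now apply (\ref{mass}). \hfill $\Box$

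\vspace{10 pt}

Part (1) covers hyperspecial level, where $M_K$ is a flag variety, and also special parahorics of ramified groups, where $M_K$ may be singular. For a Shimura curve of genus $g$, part (2) counts the nodes. It gives $(g-1)(p-1)/(p+1)$ at level $\Gamma_0(p)$, and $(g-1)(p+1)/(p-1)$ in the \v{C}erednik--Drinfeld case, in agreement with the classical descriptions of these fibers.

The following example shows that the deformation is already nontrivial on a component of a Picard modular surface.

\vspace{10 pt}

\noindent \textbf{Example} \ Take a compact unitary Shimura surface with $G_{\Q_p} = GL_3 \times \mathbb{G}_m$. Then $F$ is multiplication by $p$ on characters, and
\[
n := \# S_\tau = {\bf c}\,(p-1)^2/(p^2+p+1).
\]
Each maximal element of $\Adm$ is a translation $w = s_1 s_2 \tau$, for a suitable labeling of the simple reflections, so $\bar\tau = \bar s_2 \bar s_1$. The Schubert variety $X_w$ is the Hirzebruch surface $\F_1$. The curves $\Gamma_j = \oS_{s_j\tau}$ on the smooth surface $\oS_w$ meet transversally in $S_\tau$.

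The normal bundle of $X_{s_1\tau}$ in $X_w$ has weights $(\alpha_2, \alpha_1 + \alpha_2)$ at the fixed points $(\tau, s_1\tau)$. Subtracting $\theta_\chi$ with $\chi = (\alpha_1 + \alpha_2)/(1+p)$ leaves $(-\alpha_1/(1+p), 0)$, which is $-1/(1+p)$ times the class of the point $\tau$. The normal bundle of $X_{s_2\tau}$ has weights $(\alpha_1, \alpha_1)$. Subtracting $\theta_\chi$ with $\chi = \alpha_1/(1+p)$ leaves $(-p\alpha_2/(1+p), 0)$. Hence
\[
\Gamma_1^2 = -\frac{n}{1+p}, \qquad \Gamma_1 \cdot \Gamma_2 = n, \qquad \Gamma_2^2 = -\frac{pn}{1+p}.
\]
Setting $p = 0$ gives $n$ times the intersection form of $\F_1$. For a prime $p$, the discriminant is $p^2 + p + 1$ up to squares, and this lies strictly between $p^2$ and $(p+1)^2$. So no nonzero tautological divisor class on $\oS_w$ has square zero, whereas a fiber of $\F_1$ does. The tautological ring of $\oS_w$ is therefore not isomorphic to the rational cohomology ring of $X_w$.

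\begin{thebibliography}{99}

\bibitem{AGLR} J. Ansch\"utz, I. Gleason, J. Louren\c{c}o, and T. Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem{Brokemper} D. Brokemper, \emph{On the Chow ring of the stack of truncated Barsotti--Tate groups}, Pacific J. Math. 296 (2018).

\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim, and M. Zhang, \emph{On a conjecture of Pappas and Rapoport}, arXiv:2403.19771.

\bibitem{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem{EG1} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem{EG2} D. Edidin and W. Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998).

\bibitem{EvdG} T. Ekedahl and G. van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, Progr. Math. 269, Birkh\"auser, 2009.

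\bibitem{FYZ} T. Feng, Z. Yun, and W. Zhang, \emph{Arithmetic volumes of moduli stacks of shtukas}, arXiv:2601.18557.

\bibitem{IT} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{FMSS} W. Fulton, R. MacPherson, F. Sottile, and B. Sturmfels, \emph{Intersection theory on spherical varieties}, J. Algebraic Geom. 4 (1995).

\bibitem{vdG} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem{GLX} I. Gleason, D. G. Lim, and Y. Xu, \emph{The connected components of affine Deligne--Lusztig varieties}, arXiv:2208.07195.

\bibitem{Gonzales} R. Gonzales, \emph{Equivariant operational Chow rings of $T$-linear schemes}, Doc. Math. 20 (2015).

\bibitem{He1} X. He, \emph{Minimal length elements in some double cosets of Coxeter groups}, Adv. Math. 215 (2007).

\bibitem{He2} X. He, \emph{Kottwitz--Rapoport conjecture on unions of affine Deligne--Lusztig varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

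\bibitem{HPR} X. He, G. Pappas, and M. Rapoport, \emph{Good and semi-stable reductions of Shimura varieties}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem{HR} X. He and M. Rapoport, \emph{Stratifications in the reduction of Shimura varieties}, Manuscripta Math. 152 (2017).

\bibitem{Hirzebruch} F. Hirzebruch, \emph{Automorphe Formen und der Satz von Riemann--Roch}, Symposium internacional de topolog\'{\i}a algebraica, Mexico City, 1958.

\bibitem{Kimura} S. Kimura, \emph{Fractional intersection and bivariant theory}, Comm. Algebra 20 (1992).

\bibitem{KP} M. Kisin and G. Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).

\bibitem{KPZ} M. Kisin, G. Pappas, and R. Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, arXiv:2409.03689.

\bibitem{KK} B. Kostant and S. Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac--Moody group $G$}, Adv. Math. 62 (1986).

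\bibitem{MW} S. Mao and P. Wu, \emph{Canonical extensions of $p$-adic shtukas on toroidal compactifications of Shimura varieties}, arXiv:2605.30086.

\bibitem{PR} G. Pappas and M. Rapoport, \emph{$p$-adic shtukas and Shimura varieties}, Camb. J. Math. 12 (2024).

\bibitem{PZ} G. Pappas and X. Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).

\bibitem{Payne} S. Payne, \emph{Equivariant Chow cohomology of toric varieties}, Math. Res. Lett. 13 (2006).

\bibitem{SYZ} X. Shen, C.-F. Yu, and C. Zhang, \emph{EKOR strata for Shimura varieties with parahoric level structure}, Duke Math. J. 170 (2021).

\bibitem{Totaro} B. Totaro, \emph{Chow groups, Chow cohomology, and linear varieties}, Forum Math. Sigma 2 (2014).

\bibitem{WZ} T. Wedhorn and P. Ziegler, \emph{Tautological rings of Shimura varieties and cycle classes of Ekedahl--Oort strata}, Algebra Number Theory 17 (2023).

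\bibitem{Zhou} R. Zhou, \emph{Mod $p$ isogeny classes on Shimura varieties with parahoric level structure}, Duke Math. J. 169 (2020).

\end{thebibliography}

\end{document}
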